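\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mbf}{\boldsymbol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\n}{\boldsymbol{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\AP}{\mathrm{AP}}
\renewcommand{\bar}{\overline}

\begin{document}
\title[Optimal Asymptotics for Multilinear Averages]{Optimal Asymptotic Formulae for Multilinear Averages of Multiplicative Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the average of $f_1(L_1(\n))\cdots f_k(L_k(\n))$ over $[1,x]^l$ for arbitrary multiplicative functions with $|f_j|\le 1$ and affine forms with pairwise independent linear parts. The main term is an integral, over Dirichlet and Archimedean characters, of an explicit product of local factors. The error is $O((\log x)^{-g})$, where $g\ge3$ is the least number of forms whose linear parts are dependent, and this is best possible. With only one character for each function the error is $O((\log x)^{-1/3+\e})$, and the exponent $1/3$ is also best possible. No pretentiousness is assumed. As an application we prove a multilinear Hal\'asz inequality in which the savings from the $k$ functions multiply.
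\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main Theorems}
Fix integers $k,l,A\ge2$. We call a system $\mbf L=(L_1,\dots,L_k)$ of affine forms $\Z^l\to\Z$ \emph{admissible} if the linear parts $\dot L_j$ are non-zero, pairwise linearly independent, and have coefficients of modulus at most $A$. Let $x$ be large, put $X:=Ax$, and let $\K\subset[-x,x]^l$ be a convex set, of volume $|\K|$, such that
\begin{equation}\label{K}
0<L_j\le X\ \text{ on }\K\quad(1\le j\le k),\qquad |\K|\ge x^l(\log x)^{-A}.
\end{equation}
For multiplicative functions $f_1,\dots,f_k$ that are \emph{1-bounded}, meaning $|f_j|\le1$, we study
\[
M(f_1,\dots,f_k):=\frac1{|\K|}\sum_{\n\in\K\cap\Z^l}\ \prod_{j=1}^kf_j(L_j(\n)).
\]

Frantzikinakis and Host \cite{FH} determined the qualitative behaviour of these averages. Klurman and Mangerel \cite[Theorem 1.2]{KM} gave an explicit local-to-global formula, built from one character $\chi_j(n)n^{it_j}$ for each $f_j$. Their error term contains the pretentious distance from $f_j$ to this character on the primes above a parameter $y$, so the formula is informative only when all of these distances are small. It also has a relative error $O(1/\log y)$, and one must take $y\ll\log x\log\log x$. For non-pretentious functions they give an upper bound for systems of complexity one.

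Matthiesen \cite{Mat} obtained asymptotic formulae for a class of possibly unbounded functions. De la Bret\`eche and Granville \cite{BG} treated ternary problems such as $a+b=c$ by the circle method. For the M\"obius and von Mangoldt functions, quantitative results in every complexity are due to Tao and Ter\"av\"ainen \cite{TT} and Leng \cite{Leng}. We know of no earlier formula that saves a power of $\log x$ for all 1-bounded multiplicative functions and all admissible systems. We prove two such formulae, and determine the optimal power in each.

A \emph{character} will mean a function $\omega(n)=\chi(n)n^{it}$, where $\chi$ is primitive modulo some $q\ge1$ and $t\in\mb R$. Write $\chi=\prod_p\chi_p$, with $\chi_p$ of $p$-power conductor. For multiplicative $f$, define a function on the non-zero $p$-adic integers by
\[
f_p^\omega(p^au):=f(p^a)\,p^{-iat}\chi_p(u)\prod_{p'\ne p}\bar{\chi_{p'}}(p^a)\qquad(a\ge0,\ u\in\Z_p^\times).
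\]
The local factors attached to $\mbf\omega=(\omega_1,\dots,\omega_k)$ are
\[
M_p(\mbf\omega):=\int_{\Z_p^l}\prod_{j}f_{j,p}^{\omega_j}(L_j(\mbf u))\,d\mbf u,\qquad
M_\infty(\mbf\omega):=\frac1{|\K|}\int_\K\prod_jL_j(\mbf u)^{it_j}\,d\mbf u .
\]
Throughout, $Q:=(\log x)^B$, where $B$ is any fixed number that is large enough in terms of $k,l,A$ and the integer $g$ below. Let $\mc X$ be the set of characters with $q\le Q$ and $|t|\le Q$. Put
\[
\mb D(f,\omega;y,z)^2:=\sum_{y<p\le z}\frac{1-\operatorname{Re}f(p)\bar\omega(p)}p,\qquad
\mc D(f):=\min_{\omega\in\mc X}\mb D(f,\omega;1,X)^2 .
\]
In the theorems, $\mbf L$ is admissible, \eqref{K} holds, and the $f_j$ are arbitrary 1-bounded multiplicative functions. Implied constants depend at most on $k,l,A,g,B$ and $\e>0$.

We first state the formula that is closest in shape to that of \cite{KM}.

\begin{thm}\label{ONE}
Choose $\omega_j\in\mc X$ with $\mb D(f_j,\omega_j;1,X)^2\le\max\{\mc D(f_j),\frac13\log\log x\}$. Let $h_j$ be multiplicative, with $h_j(p^a)=1$ for $p\le Q$ and $h_j(p^a)=f_j(p^a)\bar{\omega_j}(p^a)$ for $p>Q$. Then
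\[
M(f_1,\dots,f_k)=M_\infty(\mbf\omega)\prod_{p\le Q}M_p(\mbf\omega)\prod_{j=1}^k\Big(\frac1x\sum_{n\le x}h_j(n)\Big)+O\big((\log x)^{-1/3+\e}\big).
\]
\end{thm}

A choice of $\omega_j$ always exists, and no distance appears in the error term. If $f_j$ is at finite distance from a fixed $\omega_j$, then the mean value of $h_j$ equals its Euler product up to $o(1)$, and we recover the local-to-global principle of \cite{KM}. Keeping the large primes inside a mean value follows \cite{BG}.

Our main theorem uses all the characters at once, and is much more precise.

\begin{thm}\label{MAIN}
Let $g\ge3$ be an integer such that every set of fewer than $g$ of the $\dot L_j$ is linearly independent. Put
\[
\mc M:=\Big(\frac{e^\gamma\log X}{2\pi}\Big)^k\sum_{\chi_1,\dots,\chi_k}\int_{\mb R^k}M_\infty(\mbf\omega)\prod_{p\le X}M_p(\mbf\omega)\,e^{-|\mbf t|^2/Q^2}\,d\mbf t,
\]
where $\gamma$ is Euler's constant and each $\chi_j$ runs over the primitive characters of conductor at most $Q$. If $|\K|\ge x^l/A$, then
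\begin{equation}\label{main}
M(f_1,\dots,f_k)=\mc M+O\big((\log x)^{-g}\big).
\end{equation}
For every $\K$ satisfying \eqref{K}, the same formula holds with error $O((\log x)^{-g+\e})$.
\end{thm}

One may always take $g=3$. For the system defining a Gowers norm one may take $g=4$, and for linearly independent forms any $g$ is allowed. Both error terms are optimal.

\begin{prop}\label{SHARP}
i) Fix an admissible system with non-negative coefficients whose smallest dependent set of linear parts has size $g$. Take $\K=(0,x]^l$, with $A$ large enough for \eqref{K}. There are completely multiplicative $f_j$ of modulus $1$ with
\[
\limsup_{x\to\infty}\,(\log x)^g\,|M(f_1,\dots,f_k)-\mc M|>0.
\]
ii) The exponent $1/3$ in Theorem \ref{ONE} cannot be increased.
\end{prop}

\begin{rem}
Montgomery and Vaughan \cite{MV} observed that the values of $f$ at primes close to $x$ can produce a Fourier coefficient of size $1/\log x$ at any frequency. Replacing each $f_j$ by a local model, and bounding the difference by a Gowers norm, therefore cannot give an error below $1/\log x$. To prove \eqref{main} we isolate these primes and show that they matter only when they occur in $g$ forms simultaneously.
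\end{rem}

\begin{rem}
The constant in Theorem \ref{ONE} is ineffective, because its proof uses the Siegel--Walfisz theorem. That theorem is not used for Theorems \ref{MAIN} and \ref{HAL}.
\end{rem}

\subsection{Application: A Multilinear Hal\'asz Inequality}
For systems of complexity one, the bound in \cite{KM} has the shape $e^{-c\mc D(f_j)}+(\log x)^{-c}$, for one index $j$ and a small $c>0$, with a different range of characters. We obtain the full saving of Hal\'asz's theorem from every function, in every complexity.

\begin{thm}\label{HAL}
There is $C=C(k)$ such that
\[
M(f_1,\dots,f_k)\ll\prod_{j=1}^k\Big((1+\mc D(f_j))e^{-\mc D(f_j)}+\frac{(\log\log x)^C}{\log x}\Big).
\]
\end{thm}

\begin{rem}
The formula of \cite{KM} also applies to boxes with one side as short as a power of $\log x$. We do not treat such boxes. With our range of characters, some condition like \eqref{K} is necessary. Indeed, take $\mbf L=(n_1,n_1+n_2)$, $\K=(0,x]\times(0,x/Q^3]$ and $f_1(n)=\bar{f_2(n)}=n^{iQ^2}$. The average tends to $1$, although $\mc D(f_j)\to\infty$.
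\end{rem}

\section{Auxiliary Results}
Write $\LL:=\log x$ and $e(\theta):=e^{2\pi i\theta}$. The positive constants $c,C$, and exponents written $O(1)$, may change from line to line but \emph{never depend on $B$}. It is convenient to put $\Lambda:=x^{-l}|\K|\,M$.

For a function $\phi$ on $[1,X]$, extended by zero, $\|\phi\|_r$ is its normalized $L^r$ norm and $\|\phi\|_U$ its normalized Gowers $U^k$ norm. Thus $\|\phi\|_U^{2^k}$ is the average of
\[
\prod_{\mbf\epsilon\in\{0,1\}^k}\mc C^{|\mbf\epsilon|}\phi(n+\mbf\epsilon\cdot\mbf h)
\]
over the cubes in $[1,X]$, where $\mc C$ is complex conjugation. We call the forms $n+\mbf\epsilon\cdot\mbf h$ the \emph{cube system}. Let $\|\phi\|_\AP$ be the maximum of $X^{-1}|\sum_{n\in P}\phi(n)|$ over progressions $P\subset[1,X]$. We use the standard inequalities $\|\phi\|_\AP\ll\|\phi\|_U\ll\|\phi\|_{2^k}$. The symbol $*$ denotes Dirichlet convolution.

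\subsection{Bilinear Sums}

\begin{prop}\label{BIL}
There is $C_0=C_0(k)\ge1$ with the following property. Let $0<\delta<1/10$ and $H:=\exp((\log1/\delta)^{C_0})$. Suppose that on $[1,X]$ we have $|b|\le1/\delta$ and $b=\int\alpha*\beta\,d\mu$, where $\|\mu\|\le1/\delta$, the functions $\alpha,\beta$ are 1-bounded, and each $\alpha$ is supported on some $(V,2V]$ with $H\le V\le X/H$. If $\|b\|_U\ge\delta$, then $\|b\|_\AP\ge1/H$.
\end{prop}

We use the terminology of \cite{Leng}. Call a quantity \emph{controlled} if it is at most $\exp((\log1/\delta)^{O_k(1)})$, and \emph{large} if its reciprocal is controlled. A nilsequence $\Phi(\mathsf g(\cdot)\Gamma)$ on $G/\Gamma$ is controlled if it has degree $O_k(1)$, dimension $(\log1/\delta)^{O_k(1)}$, and controlled complexity and Lipschitz norm. Let $G_{(s)}$ denote the $s$th term of the lower central series. We quote four results.

\begin{itemize}
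\item[(N1)] \cite[Theorem 1.2]{LSS} A 1-bounded function with large $U^k$ norm has large correlation with a controlled nilsequence.
\item[(N2)] \cite[Lemma A.6]{Leng}, \cite[Lemma 3.10]{Ter} Suppose that a 1-bounded function has large correlation with a controlled nilsequence of step $s\ge1$. Then it has large correlation with a controlled nilsequence that either has smaller step, or has step $s$ and a non-zero $G_{(s)}$-frequency $\xi$ of controlled size.
\item[(N3)] \cite[Theorem 4]{Leng} Suppose that a nilsequence of the last kind, in $O(1)$ variables, has large mean on a box whose sides exceed a suitable controlled quantity. Then there are horizontal characters $\eta_i$ of controlled size such that the $\eta_i\circ\mathsf g$ have controlled smoothness norms on the box, and $\xi$ annihilates every commutator of $s$ elements of $\bigcap_i\ker\eta_i$.
\item[(N4)] \cite[Lemma A.1]{Leng}, \cite[Lemma 3.12]{Ter} Suppose that the $\eta_i$ have controlled size and the $\eta_i\circ\mathsf g$ have controlled smoothness norms on $[1,X]$. Then $\mathsf g=\epsilon\,\mathsf g'\gamma$, where $\epsilon$ is smooth, $\gamma\Gamma$ is periodic, and $\mathsf g'$ is a polynomial sequence in the rational subgroup $\bigcap_i\ker\eta_i$. All parameters are controlled.
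\end{itemize}
The use of (N3) in four variables below follows Ter\"av\"ainen \cite{Ter}.

\begin{proof}[Proof of Proposition \ref{BIL}]
Suppose that, for some progression $P$, the function $b1_P$ has large correlation on $[1,X]$ with a controlled nilsequence of step $s\ge1$. By (N1) this holds for some $s=O_k(1)$. We show that it then holds with a smaller step. At step $0$ the nilsequence is constant, and the proposition follows. By (N2), we may assume that $\Phi$ has a non-zero frequency $\xi$.

The common difference $d$ of $P$ is controlled, and for some $\alpha,\beta,V$ the sum
\[
X^{-1}\sum_{V<u\le2V}\ \sum_{v\le X/V}\alpha(u)\beta(v)1_P(uv)\Phi(\mathsf g(uv)\Gamma)
\]
is large. Split the two ranges into progressions of difference $d$ and diameters $\asymp\rho V$ and $\asymp\rho X/V$, with $1/\rho$ a sufficiently big controlled quantity. Then $1_P(uv)$ is constant on each product of progressions, apart from products containing $O(\rho X)$ pairs in all. So on one product, parametrized by $u=u_0+du'$ and $v=v_0+dv'$, the mean of $\alpha(u)\beta(v)\Phi(\mathsf g(uv)\Gamma)$ is large.

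Two applications of Cauchy--Schwarz show that $\Phi\otimes\bar\Phi\otimes\bar\Phi\otimes\Phi$ has large mean along
\[
\big(\mathsf g(u_1v_1),\mathsf g(u_1v_2),\mathsf g(u_2v_1),\mathsf g(u_2v_2)\big).
\]
This is a polynomial sequence in $(u_1',u_2',v_1',v_2')$ for the filtration $(G_{\lceil i/2\rceil}^4)_i$. Apply (N3), let $\eta_i$ be the restrictions of the resulting characters to the first factor, and put $G':=\bigcap_i\ker\eta_i$. Taking commutators in $G'\times\{1\}^3$ shows that $\xi$ annihilates $G'_{(s)}$.

Write $\eta_i(\mathsf g(n))=\sum_a\theta_an^a$. For $a\ge1$, the monomial $(u_1'v_1')^a$ arises only from the first factor, and its coefficient is
\[
d^{2a}\sum_{a'\ge a}\binom{a'}a^2\theta_{a'}(u_0v_0)^{a'-a}.
\]
By (N3), a bounded positive integer multiple of this is within $K/X^a$ of an integer, with $K$ controlled. Since $u_0v_0\ll X$, downward induction on $a$ gives a controlled integer $q_i\ge1$ such that $X^a\|q_i\theta_a\|_{\mb R/\Z}$ is controlled for all $a\ge1$.

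Apply (N4) to the characters $q_i\eta_i$. Pass to a subprogression of $P$, keeping a large correlation, on which $\gamma\Gamma=\gamma_0\Gamma$ and $\epsilon$ may be replaced by a constant $\epsilon_0$. We take $\gamma_0$ in the fundamental domain. The nilsequence becomes $\Phi'(\gamma_0^{-1}\mathsf g'(n)\gamma_0\Gamma)$, where $\Phi'(y):=\Phi(\epsilon_0\gamma_0y)$. Since $G'$ is normal, this is a nilsequence on $G'/(G'\cap\Gamma)$, and it is controlled by \cite[Appendix B]{Leng}. Finally, $\Phi'$ is invariant under $G'_{(s)}$. It therefore descends to a controlled nilsequence of smaller step, by \cite[Lemma 3.10]{LSS}.
\end{proof}

From now on we put
\[
R:=\exp((\log\LL)^{C_0+1}),\quad w:=R^{\log\LL},\quad W:=w^{\log w},\quad Z:=\exp(\LL^{1/5}),
\]
and $\kappa:=\prod_{p\le w}(1-1/p)^{-1}\asymp\log w$. Each of $Q,R,w,W,Z,x$ exceeds every fixed power of its predecessor, while $\log W=(\log\LL)^{O_k(1)}$. A quantity is \emph{negligible} if it is $O(w^{-c})$. It remains so after multiplication by $R^{O(1)}$.

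Let $\RR$ be the set of positive integers with no prime factor $p\le w$, and let $n_\RR$ be the largest divisor of $n$ in $\RR$. Call $n\le X$ \emph{typical} if $n_\RR>X/W$. By Rankin's trick with exponent $1/\log w$, the sum of $1/m$ over $w$-smooth $m\ge\sqrt W$ is negligible. Hence the atypical integers have negligible density.

\subsection{Sieve Weights}
Define
\[
\nu_{y,z}(n):=\prod_{y<p\le z}\Big(1-\frac1p\Big)^{-1}1_{p\nmid n},
\]
which is $1$ when $z\le y$. Lemmas \ref{SIEVE} and \ref{LOCAL} apply to every admissible system of bounded size, including a single form.

\begin{lem}\label{SIEVE}
Let $3\le y\le W^2$, $y_j\ge y$ and $z_j\le x$, and let $m\le Z$ be $y$-smooth. Let $\n$ range over a residue class modulo $m$ in a convex set of diameter $O(x)$ and volume at least $x^{l-1/2}$. Then the mean of $\prod_j\nu_{y_j,z_j}(L_j(\n))$ is $O(1)$. It is $1+O(y^{-c})$ if all $z_j\le x^{1/\log y}$.
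\end{lem}

\begin{proof}
A large prime $p$ divides one of $t$ given forms with probability $t/p+O(p^{-2})$. Each class modulo $dm$ contains the expected number of points, up to $O(x^{l-1})$. Both claims follow from the fundamental lemma of sieve theory with level $x^c$. For the first claim we sieve only by the primes in $(C,x^c]$.
\end{proof}

Expanding the $U^2$ norm of $\nu_{y,z}-1$, we deduce that if $z\le x^{1/\log y}$ and $x^{9/10}\le N\ll x$, then
\begin{equation}\label{nuhat}
\sup_\theta\Big|\sum_{n\le N}(\nu_{y,z}(n)-1)e(n\theta)\Big|\ll Ny^{-c}.
\end{equation}

We need a quantitative form of the generalized von Neumann theorem of \cite{GT}.

\begin{lem}\label{GVN}
Let $1/w\le\delta\le1/3$ and $1/\delta\le y\le W^2$. Let $\phi_i=\nu_iG_i$ be functions on $[1,X]$, where $\nu_i=\nu_{y,z_i}$ and $z_i\le x^{1/\log y}$. Suppose that $\nu_j=1$ and $\|\phi_j\|_U\le\delta$ for some $j$. Let $K\ge1$ be an upper bound for $\Lambda\big((\nu_i(1+|G_i|)^{9/8})_{i}\big)$ and for $\|\phi_j\|_r$, where $r$ is a sufficiently large constant. Then
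\[
\Lambda(\phi_1,\dots,\phi_k)\ll K^{O(1)}\delta^c.
\]
\end{lem}

\begin{proof}
First suppose that all $|G_i|\le1$, and put $\eta:=\delta^{1/k}$. Choose bounded $\mbf a_i\in\Z^l$ such that $\dot L_{i'}(\mbf a_i)=0$ exactly when $i'=i$. Replace $\n$ in the summand by $\n+\sum_is_i\mbf a_i$, and average over $1\le s_i\le\eta x$. The boundary of $\K$ is covered by $O(\eta^{1-l})$ cubes of side $\eta x$, so this costs $O(\eta)$ by Lemma \ref{SIEVE}.

Take absolute values for each $(\n,s_j)$, and extend $\n$ to $[-x,x]^l$. For each $i\ne j$ in turn, bound the copies of $\phi_i$ by $\nu_i$ and apply Cauchy--Schwarz with these weights, duplicating $s_i$. The weights have mean $O(1)$, so
\[
|\Lambda|\ll\eta+\Big|\E\ \mc W\prod_{\mbf\epsilon\in\{0,1\}^{k-1}}\mc C^{|\mbf\epsilon|}\phi_j\Big(L_j(\n)+\sum_{i\ne j}s_i^{(\epsilon_i)}\dot L_j(\mbf a_i)\Big)\Big|^{2^{1-k}}.
\]
Here $\mc W$ is a product of sieve weights at pairwise independent forms, all of which involve $s_j$, and nothing else depends on $s_j$. Lemma \ref{SIEVE} gives $\E|\E_{s_j}\mc W-1|^2\ll\delta^c$, so we may replace $\mc W$ by $1$. The average over the $s_i^{(\epsilon_i)}$ is then non-negative, and we may sum over all integer values $n$ of $L_j(\n)$. The result is
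\[
\ll\eta^{-k}\,\E_{|\mbf h|\ll x}\Big|\frac1x\sum_n\prod_{\mbf\epsilon\in\{0,1\}^{k-1}}\mc C^{|\mbf\epsilon|}\phi_j(n+\mbf\epsilon\cdot\mbf h)\Big|\ll\eta^{-k}\delta^{2^{k-1}}\le\delta .
\]

In general, replace each $G_i$ by $G_i1_{|G_i|\le T}$. This changes $\Lambda$ by $O(KT^{-1/8})$, and changes $\phi_j$ by $K^{O(1)}T^{1-r/2^k}$ in $L^{2^k}$. The bounded case gives
\[
\Lambda\ll KT^{-1/8}+K^{O(1)}T^k(\delta+T^{-r/2^k})^c.
\]
Take $T=\delta^{-2^k/r}$, with $r$ large.
\end{proof}

\subsection{Model Functions}
For a 1-bounded multiplicative $f$, let $f_s$ be its restriction to the $w$-smooth integers. Put $N(\omega):=q(1+|t|)$. For $q\le w$ define
\[
f^\omega(n):=f(n/n_\RR)\,\omega(n_\RR)=\big(f_s*\omega1_\RR\big)(n)=n^{it}\prod_{p\le w}f_p^\omega(n).
\]

\begin{lem}\label{LOCAL}
Let $N(\omega_j)\le w$, and let $\Theta$ be a 1-bounded function on $\Z^l$ of period at most $Z$. With no lower bound on $|\K|$, we have
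\[
\sum_{\n\in\K}\Theta(\n)\prod_jf_j^{\omega_j}(L_j(\n))
=|\K|M_\infty(\mbf\omega)\int_{\wh\Z^l}\Theta(\mbf u)\prod_{p\le w}\prod_jf_{j,p}^{\omega_j}(L_j(\mbf u))\,d\mbf u+O\Big(\frac{x^l}Z\Big).
\]
\end{lem}

\begin{proof}
Let $\phi_p:=\prod_jf_{j,p}^{\omega_j}\circ L_j$. Redefine it to be $0$ wherever some $L_j$ is divisible by a power of $p$ exceeding $Z^2$. This changes both sides by $O(x^lw/Z^2)$, and $\phi_p$ now has period at most $Z^3$. Absorb into $\Theta$ the $O(\log w)$ factors with $p\mid q_1\cdots q_k$.

For the other primes write $\phi_p=1+\psi_p$, so that $\int|\psi_p|\ll1/p$. Put $J:=\lfloor\LL^{1/2}\rfloor$ and $\psi_I:=\prod_{p\in I}\psi_p$. Then
\[
\prod_p\phi_p=\sum_{|I|<J}\psi_I+\sum_{|I|=J}\psi_I\prod_{p>\max I}\phi_p=\sum_{|I|<J}\psi_I+O\Big(\sum_{|I|=J}|\psi_I|\Big).
\]
There are $x^{o(1)}$ terms, and each has period $x^{o(1)}$, even after multiplication by $\Theta$. At distance $\sqrt x$ or more from $\partial\K$, the gradient of $\prod_jL_j^{it_j}$ is $O(w/\sqrt x)$. Splitting into residue classes, we may therefore replace all sums by integrals with total error $x^{l-1/2+o(1)}$. On either side, the terms with $|I|=J$ contribute $\ll x^l(C\log\log w)^J/J!\ll x^l/Z$.
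\end{proof}

Let $\tau$ be the divisor function, and put
\[
\sigma_D(n):=(\log D)^2\sum_{d\mid n,\ d\le D}\tau(d),\qquad
\varpi(n):=\Big(\sum_{w<p\le2w}\frac1p\Big)^{-1}\sum_{w<p\le2w}1_{p\mid n}.
\]
Expanding the power and applying Lemma \ref{SIEVE}, we get, for fixed $r$ and $3\le D\le y$,
\begin{equation}\label{sigma}
x^{-l}\sum_{\n\in[-x,x]^l}\sigma_D(L_i(\n))^r\prod_j\nu_{y,z_j}(L_j(\n))\ll(\log D)^{O_r(1)}.
\end{equation}

\begin{lem}\label{MODEL}
Let $N(\omega)\le w$.

i) We have $\|f^\omega\|_U\ll N(\omega)^{-c}$. If $p^a\|q$, then $\|f_p^\omega\|_{U^k(\Z_p)}\ll p^{-ca}$.

ii) For $3\le D\le Q$ there is a function $f_D^\omega\ll\sigma_D$ with $\|f^\omega-f_D^\omega\|_U\ll D^{-c}$. It vanishes if $N(\omega)>D$. Otherwise it is a sum of at most $D$ functions $n^{it}\psi(n)$, where $|\psi|\le D$ and $\psi$ has period at most $D^2$.

iii) The norm $\|(\varpi-1)f^\omega\|_U$ is negligible.
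\end{lem}

\begin{proof}
In each case we expand the $2^k$th power of the norm and apply Lemma \ref{LOCAL} to the cube system. Up to $O(Z^{-1/2})$, the result is $M_\infty$ times the corresponding integral over $\wh\Z^{k+1}$.

i) Splitting by $p$-adic valuation, the triangle inequality gives
\[
\|f_p^\omega\|_{U^k(\Z_p)}\le\sum_{b\ge0}p^{-b(k+1)/2^k}\|\chi_p\|_{U^k(\Z/p^a\Z)}.
\]
For $a=1$ the last norm is $O(p^{-c})$, by Weil's bound. For $a\ge2$, put $b:=\lfloor a/2\rfloor$. Then $z\mapsto\chi_p(1+p^{a-b}z)$ is a primitive additive character modulo $p^b$. Let $\mc P(n,\mbf h)$ be the numerator of $\sum_{\mbf\epsilon}(-1)^{|\mbf\epsilon|}(n+\mbf\epsilon\cdot\mbf h)^{-1}$, a fixed non-zero integer polynomial. Averaging over $n\mapsto n+p^{a-b}z$ leaves only the cubes with $p^b\mid\mc P$, and these have density $O(p^{-cb})$. This proves the local bound. All local factors are at most $1$, so their product is $O(q^{-c})$.

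After rescaling to unit size, the phase in $M_\infty$ has $n$-derivative $t\mc P/\prod_{\mbf\epsilon}(n+\mbf\epsilon\cdot\mbf h)$. The set $|\mc P|\le\eta$ has measure $O(\eta^c)$. By the first derivative test, its complement contributes $O(1/\eta|t|)$. Hence $M_\infty\ll(1+|t|)^{-c}$.

ii) By i) we may suppose that $N(\omega)\le D$. Write $f_p^\omega=\sum_{a\ge0}\psi_{p,a}$ as follows. If $p\mid q$, then $\psi_{p,a}$ is the restriction of $f^\omega_p$ to $p^a\Z_p^\times$. If $p\nmid q$, then $\psi_{p,0}$ is the mean of $f_p^\omega$, and for $a\ge1$ the function $\psi_{p,a}$ is the difference of its conditional expectations modulo $p^a$ and modulo $p^{a-1}$. In both cases $|\psi_{p,0}|\le1$, and for $a\ge1$,
\[
|\psi_{p,a}(n)|\le2(n,p^a)/p^a,\qquad\int|\psi_{p,a}|\le4p^{-a}.
\]
For $w$-smooth $d=\prod p^{a_p}$ put $\psi_d:=\prod_{p\le w}\psi_{p,a_p}$, and set $f_D^\omega(n):=n^{it}\sum_{d\le D}\psi_d(n)$. The function $\psi_d$ has period $qd$, and $|\psi_d(n)|\le\tau(d)(n,d)/d$. This gives $f_D^\omega\ll\sigma_D$.

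It remains to bound the sum of $|\int\prod_{\mbf\epsilon}\mc C^{|\mbf\epsilon|}\psi_{d_{\mbf\epsilon}}(n+\mbf\epsilon\cdot\mbf h)|$ over all $d_{\mbf\epsilon}>D$. Insert the weight $(d_{\mbf0}/D)^{1/2}$ and drop the size conditions, to get an Euler product. Consider a local term whose largest exponent is $a\ge1$. It is always $O(p^{-a})$. If $p\nmid q$, it vanishes unless a second exponent is positive. It is then $O(p^{-a-1})$, because any two vertices of the cube are independent. The sum is therefore
\[
\ll D^{-1/2}\prod_{p\mid q}\big(1+O(p^{-1/2})\big)\prod_{p\nmid q}\big(1+O(p^{-3/2})\big)\ll D^{-1/4}.
\]

iii) The primes in $(w,2w]$ contribute an independent factor of size
\[
\ll(\log w)^{2^k}\sum_{(p_{\mbf\epsilon})}\Big|\int\prod_{\mbf\epsilon}\Big(1_{p_{\mbf\epsilon}\mid n+\mbf\epsilon\cdot\mbf h}-\frac1{p_{\mbf\epsilon}}\Big)\Big|.
\]
A prime that occurs once gives the factor $0$, and a repeated prime gives $O(p^{-2})$. So the sum is $O(1/w)$.
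\end{proof}

\subsection{Projection onto Characters}
For $Q\le T\le R$, define a measure on characters by
\[
\int\Phi(\omega)\,d_T\omega:=\frac\kappa{2\pi}\sum_{q\le T}\ \sideset{}{^*}\sum_{\chi\ (q)}\int_{\mb R}\Phi(\chi n^{it})e^{-t^2/T^2}dt .
\]
Call $G$ \emph{rough} if $|G(r)|\le(\log3r)^2$ and $G$ is supported on integers whose prime factors all lie in $(w,X]$. Put $\wh G(\omega):=\sum_rG(r)\bar\omega(r)/r$, which is $O(\LL^3)$, and
\[
\Pi_TG(r):=1_\RR(r)\int\wh G(\omega)\omega(r)\,d_T\omega=\kappa1_\RR(r)\sum_\chi a_\chi(r)\chi(r).
\]
Here
\[
a_\chi(y):=\sum_r\frac{G(r)\bar\chi(r)}rK_T\Big(\log\frac yr\Big),\qquad K_T(v):=\frac T{2\sqrt\pi}e^{-T^2v^2/4}.
\]
Note that $f_s*\Pi_TG=\int\wh G(\omega)f^\omega\,d_T\omega$. The range $|t|>R^2$ has measure $O(e^{-R})$, and we discard it without comment.

Apply Lemma \ref{LOCAL} to one form, with $f(p^a)=0$ for all $a\ge1$. For $Y\le X$ and $N(\omega)\le w$ this gives
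\begin{equation}\label{orth}
\sum_{r\le Y}1_\RR(r)\omega(r)=\frac{1_{q=1}}\kappa\int_0^Yy^{it}dy+O(X/Z).
\end{equation}
Expanding the power, we deduce for each fixed even $b$ that
\begin{equation}\label{mom}
\sum_{r\le Y}|\Pi_TG(r)|^b=\kappa^{b-1}\int_{x^{3/4}<y\le Y}\Big\|\sum_\chi a_\chi(y)\chi\Big\|^b_{L^b(\wh\Z^\times)}dy+O(XZ^{-1/2}).
\end{equation}
For $y$ in this range, split the sum defining $a_\chi(y)$ into intervals. Up to $O(1/Z)$, it is a linear combination of sums
\begin{equation}\label{short}
\sum_{r\in I}\gamma_r\bar\chi(r),\qquad I\subset[y/3,3y],\quad|I|\asymp y/T,\quad|\gamma_r|\le|G(r)|/|I| .
\end{equation}
The coefficients of this combination have bounded $\ell^1$ norm, and neither they nor the $\gamma_r$ depend on $\chi$.

We also recall the Bombieri--Davenport large sieve \cite{Bom}. If $I\subset[y/3,3y]$ is an interval with $|I|\ge y^{2/3}$, and $T\le y^{1/4}$, then
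\begin{equation}\label{BD}
\sum_{q\le T}\ \sideset{}{^*}\sum_{\chi\ (q)}\Big|\sum_{p\in I}\gamma_p\bar\chi(p)\Big|^2\ll\frac{|I|}{\log y}\sum_{p\in I}|\gamma_p|^2 .
\end{equation}
Combined with Gallagher's lemma \cite{Gal} on $t$-intervals of length $R$, it gives
\begin{equation}\label{LS}
\int\Big|\sum_{w<p\le X}\frac{\gamma_p\bar\omega(p)}p\Big|^2d_R\omega\ll\kappa\sum_p\frac{|\gamma_p|^2}{p\log p}.
\end{equation}

\begin{lem}\label{PROJ}
If $G$ is rough and $\alpha$ is 1-bounded, then
\[
\big\|\alpha*\big((G-\Pi_TG)1_{(X/W,X]}\big)\big\|_\AP\ll\LL^3T^{-1/2}.
\]
\end{lem}

\begin{proof}
Only the values $\alpha(m)$ with $m\le W$ matter. It suffices to show that
\[
\sum_{r\in P}(G-\Pi_TG)(r)\ll\kappa\LL^2YT^{-1/2}
\]
for progressions $P\subset[1,Y]$ with $X/W\le Y\le X$. Let $d$ be the common difference of $P$. By \eqref{mom}, \eqref{short} and the usual large sieve, $\sum_{r\le Y}|\Pi_TG(r)|^2\ll\kappa\LL^4Y$. If $d>T$, the claim follows by Cauchy--Schwarz.

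If $d\le T$, we may assume that $P$ lies in a reduced class, and expand in characters modulo $d$. On $\RR$, each of these agrees with a primitive $\chi$ of conductor at most $T$. For $Y'\le Y$, \eqref{orth} shows that $\sum_{r\le Y'}\Pi_TG(r)\bar\chi(r)$ equals, up to $O(XZ^{-1/2})$,
\[
\int_0^{Y'}a_\chi(y)\,dy=\int_{\mb R}K_T(v)e^v\sum_{r\le Y'e^{-v}}G(r)\bar\chi(r)\,dv=\sum_{r\le Y'}G(r)\bar\chi(r)+O\Big(\frac{\LL^2Y}T\Big).\qedhere
\]
\end{proof}

\begin{lem}\label{APPROX}
Let $G$ be rough, with $\int|\wh G|\,d_R\omega\ll\LL^{O(1)}$. Suppose that on $[1,X]$ the function $f_s*G$ is a sum of $\LL^{O(1)}$ convolutions $\alpha*\beta$, where $\alpha,\beta\ll\LL^{O(1)}$ are supported on $(w,X]$. Then $\|f_s*(G-\Pi_RG)\|_U\ll1/Q$.
\end{lem}

\begin{proof}
Put $b:=f_s*G-\varpi\cdot(f_s*\Pi_RG)$. By Lemma \ref{MODEL} iii), it differs negligibly in $\|\cdot\|_U$ from $f_s*(G-\Pi_RG)$. So $\|b\|_\AP\ll R^{-1/3}$, by Lemma \ref{PROJ}. Up to a factor $\asymp\log w$, the function $\varpi f^\omega$ is the convolution of $f^\omega$ with the restriction of $\omega$ to the primes in $(w,2w]$. After dyadic splitting, $b$ therefore has the form required in Proposition \ref{BIL} with $\delta=1/Q$. In that proposition $H=R^{o(1)}$, so $\|b\|_U<1/Q$.
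\end{proof}

The next lemma is a multiplicative analogue of the Ionescu--Wainger theorem \cite{IW}. Its proof uses a form of the hypercontractive inequality of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

\begin{lem}\label{MOM}
Let $G$ be 1-bounded and supported on the primes in $(w,X]$, and let $X/W\le Y\le X$. For every fixed even $b$,
\[
\sum_{r\le Y}|\Pi_QG(r)|^2\ll\kappa Y\LL^{-2},\qquad\sum_{r\le Y}|\Pi_QG(r)|^b\ll_bY\LL^{-b+\e}.
\]
\end{lem}

\begin{proof}
By \eqref{mom} and \eqref{short}, it suffices to estimate $\Phi:=\sum_\chi a_\chi\chi$ on $\prod_{p\le Q}\Z_p^\times$, where $a_\chi=\sum_{p\in I}\gamma_p\bar\chi(p)$ and $|\gamma_p|\le1/|I|$. By \eqref{BD} and the Brun--Titchmarsh inequality, $\sum_\chi|a_\chi|^2\ll\LL^{-2}$. This proves the first bound.

Let $a$ be a vector and $\zeta$ a random vector of mean zero in a Hilbert space. For a small $\rho=\rho(b)>0$, Taylor's theorem gives
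\[
\E\|a+\rho\zeta\|^b\le\|a\|^b+\|a\|^{b-2}\E\|\zeta\|^2+\E\|\zeta\|^b\le(\E\|a+\zeta\|^2)^{b/2}+\E\|\zeta\|^b .
\]
Apply this to each coordinate in turn, absorbing that coordinate into the Hilbert space in the first term. Let $S(\chi)$ be the set of primes dividing the conductor of $\chi$. We obtain
\begin{equation}\label{hyper}
\E|\Phi|^b\le\sum_S\E_{u_S}\big(\E_{u_{S^c}}|\Phi_S(u)|^2\big)^{b/2},\qquad
\Phi_S:=\sum_{\chi:\,S(\chi)\supset S}\rho^{-|S(\chi)|}a_\chi\chi,
\end{equation}
where $S$ runs over sets of primes. Since $C^{|S(\chi)|}\ll\LL^\e$, we have $\sum_S\E|\Phi_S|^2\ll\LL^{-2+\e}$. It is thus enough to prove that $\E_{u_{S^c}}|\Phi_S|^2\ll\LL^{-2+\e}$ for every $S$ and $u_S$.

Write $\chi=\chi_1\psi$, where the conductor $d$ of $\chi_1$ has $S$ as its set of prime factors, and the conductor of $\psi$ is coprime to $d$. There are $O(\LL^\e)$ such $d\le Q$, and
\[
\sideset{}{^*}\sum_{\chi_1\ (d)}\chi_1(u)\bar{\chi_1}(p)=\sum_{m\mid d}\mu(d/m)\varphi(m)1_{p\equiv u\ (m)} .
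\]
By Parseval's identity in $\psi$, it remains to show that for $m\le Q$,
\begin{equation}\label{bessel}
\sum_\psi\Big|\sum_{p\in I,\ p\equiv u\ (m)}\gamma_p\bar\psi(p)\Big|^2\ll m^{-2}\LL^{-2+\e},
\end{equation}
where $\psi$ is primitive, with conductor at most $Q$ and coprime to $m$.

Let $\nu:=\nu_{w,z}$ with $z=x^{1/\log w}$, so that $\nu(p)\asymp\LL/(\log w)^2$ for $p\in I$. By Lemma \ref{SIEVE}, the matrix with entries $\frac m{|I|}\sum_{n\in I,\,n\equiv u\,(m)}\nu\psi\bar{\psi'}(n)$ is bounded on the diagonal and negligible off it. Its norm is therefore $O(1)$. By duality, the left side of \eqref{bessel} is
\[
\ll\frac{|I|}m\sum_{p\in I,\ p\equiv u\ (m)}\frac{|\gamma_p|^2}{\nu(p)}\ll\frac{(\log w)^4}{m^2\LL^2}.\qedhere
\]
\end{proof}

\subsection{Two Decompositions}
From now on we assume that every $f=f_j$ satisfies $f(p)=0$ for $p>X$, and $f(p^a)=f(p)^a/a!$ for $p>w$. This changes the averages and main terms in our theorems negligibly, and does not change the distances. Put $F:=f1_\RR$. Then $f=f_s*F$, and
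\[
\wh F=e^P,\qquad P(\omega):=\sum_{w<p\le X}\frac{f(p)\bar\omega(p)}p .
\]

Write $F=1_{\{1\}}+F^\sharp+F^\flat$, with $F^\sharp$ supported on primes and $F^\flat$ on composite numbers. Put $f^\flat:=f_s*F^\flat$, which is 1-bounded. With $\Omega$ counting prime factors with multiplicity, we have the exact identity of Ramar\'e type
\[
f^\flat(n)=\sum_{pm=n,\ p>w}f(p)\,\frac{f(m)1_{m_\RR>1}}{1+\Omega(m_\RR)}.
\]
Also $\wh{F^\flat}=e^P-1-P\ll\LL|P|^2$, so $\int|\wh{F^\flat}|\,d_R\omega\ll\LL$ by \eqref{LS}. Thus Lemma \ref{APPROX} applies to $F^\flat$. We have $d_Q\omega\le d_R\omega$, and the ratio of these measures is $1+O(1/Q)$ where $N(\omega)\le\sqrt Q$. By Lemma \ref{MODEL} i) and ii), for $3\le D\le Q$,
\begin{equation}\label{flat}
\|f^\flat-f_s*\Pi_QF^\flat\|_U\ll\LL Q^{-c},\qquad
\Big\|f^\flat-\int\wh{F^\flat}(\omega)f_D^\omega\,d_R\omega\Big\|_U\ll\LL D^{-c}.
\end{equation}

The second decomposition is less accurate, but avoids the factor $\LL$. It adapts the triple convolution of Granville, Harper and Soundararajan \cite{GHS}.

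\begin{lem}\label{STAR}
Let $\Delta$ run over the powers of $2$ in $[\log W,2\log X]$. For each $\Delta$, choose $\theta_\Delta(\omega)$ to be either $\Delta/\LL$ or $\exp(-\mb D(f,\omega;w,X)^2)$. There is a rough function $F^*$, which is 1-bounded on $[1,X]$, with the following properties.

i) For typical $n$, we have $(F-F^*)(n_\RR)\ll\frac{\log W}\LL\sum_\Delta\nu_{e^\Delta,\sqrt X}(n)$.

ii) We have $|\wh{F^*}|\,d_R\omega\le\sum_\Delta\theta_\Delta\,d\pi_\Delta$, for positive measures $\pi_\Delta$ of mass $O(1)$.

iii) Let $\mu$ be the restriction of $\wh{F^*}\,d_R\omega$ to $\mc X$, and put $\tilde f:=\int f^\omega d\mu$. Then $\|f_s*F^*-\tilde f\|_U\ll Q^{-c}$.
\end{lem}

\begin{proof}
On the primes $p\in(w,X]$ define
\[
\alpha_\Delta(p):=\frac{f(p)\log p}{\log X\log(X/p)}1_{\Delta/2<\log(X/p)\le\Delta},\qquad\beta_\Delta(p):=f(p)\log p\,1_{p\le e^\Delta}.
\]
Let $F_\Delta$ be the restriction of $F$ to the $e^\Delta$-smooth integers for the first choice of $\theta_\Delta$, and $F$ itself for the second. Set $F^*:=\sum_\Delta\alpha_\Delta*\beta_\Delta*F_\Delta$. This is rough. For $m\le e^\Delta$ we have $\beta_\Delta*F_\Delta(m)=F(m)\log m$. Hence, for $r\le X$,
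\[
F^*(r)=F(r)\sum_{p^a\|r}\frac{a\log p}{\log X}\cdot\frac{\log(r/p)}{\log(X/p)},
\]
where primes lying in none of the ranges $\Delta/2<\log(X/p)\le\Delta$ are omitted. The omitted primes exceed $X/W$. Thus $|F^*(r)|\le1$, and if $r>X/W$ then
\[
|F(r)-F^*(r)|\le\frac{\log W}{\log X}+\sum_{p^a\|r}\frac{a\log p}{\log X}\min\Big\{1,\frac{\log W}{\log(X/p)}\Big\}.
\]
Take $r=n_\RR$. The first term and the primes $p\le\sqrt X$ contribute $O(\log W/\LL)$, which is covered by the largest $\Delta$ in i). There is at most one prime $p>\sqrt X$. For it, take the least $\Delta\ge\log(X/p)$. Its contribution is $O(\log W/\Delta)$. Also $n$ has no prime factor in $(e^\Delta,\sqrt X]$, so $\nu_{e^\Delta,\sqrt X}(n)\gg\LL/\Delta$. This proves i).

By \eqref{LS}, we have $\int|\wh{\alpha_\Delta}|^2d_R\omega\ll\kappa/(\LL^2\Delta)$ and $\int|\wh{\beta_\Delta}|^2d_R\omega\ll\kappa\Delta$. So $\int|\wh{\alpha_\Delta}\wh{\beta_\Delta}|\,d_R\omega\ll\kappa/\LL$. By Mertens' theorem, $\kappa|\wh{F_\Delta}|/\LL\ll\theta_\Delta$ for either choice. This proves ii).

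Lemma \ref{APPROX} applies to $F^*$, with $\alpha=\alpha_\Delta$ and $\beta=\beta_\Delta*F_\Delta*f_s$. By ii) and Lemma \ref{MODEL} i), the characters outside $\mc X$ contribute $O(Q^{-c})$ in $\|\cdot\|_U$. This proves iii).
\end{proof}

Make the first choice for every $\Delta$, so that $\|\mu\|\ll1$. The function $f^\flat-f_s*F^*$ is bounded, and its $L^1$ norm is $O(\LL^{-1/2})$ by i) and Lemma \ref{SIEVE}. Consequently $f_D:=\int f_D^\omega\,d\mu$ satisfies
\begin{equation}\label{fD}
f_D\ll\sigma_D,\qquad\|f^\flat-f_D\|_U\ll D^{-c}\qquad(3\le D\le\LL).
\end{equation}

\section{Proof of Theorem \ref{MAIN}}
\subsection{Isolating the Large Primes}
For $p\nmid q_1\cdots q_k$, pairwise independence gives
\begin{equation}\label{Mp}
M_p(\mbf\omega)=1+\sum_j\frac{f_j(p)\bar{\omega_j}(p)-1}p+O(p^{-2}).
\end{equation}
By the prime number theorem, it follows that
\[
(e^\gamma\log X)^k\prod_{w<p\le X}M_p(\mbf\omega)=(1+O(1/w))\,\kappa^k\prod_j\wh{F_j}(\omega_j).
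\]
Lemma \ref{LOCAL} now shows that $\mc M$ differs negligibly from $M\big((f_{j,s}*\Pi_QF_j)_j\big)$.

Define functions on $[1,X]$ by
\[
u_j:=f_{j,s}*\big(F_j^\sharp1_{(X/W,X]}\big),\qquad v_j:=f_{j,s}*\big((\Pi_QF_j^\sharp)1_{(X/W,X]}\big).
\]
Each of these convolutions has at most one non-zero term. So $|u_j|\le1$, and by Lemma \ref{MOM}, for every fixed $r$,
\begin{equation}\label{uv}
u_j\ll\frac{\log w}\LL\,\nu_{w,\sqrt x},\qquad\|v_j\|_r\ll\LL^{-1+\e}.
\end{equation}
On typical integers, $f_j=u_j+f_j^\flat$, and $f_{j,s}*\Pi_QF_j=v_j+f_{j,s}*\Pi_QF_j^\flat$ up to a negligible term. By \eqref{flat} and Lemma \ref{GVN} with all $\nu_i=1$, we may replace each $f_{j,s}*\Pi_QF_j^\flat$ by $f_j^\flat$.

For $S\subset\{1,\dots,k\}$, let $(u_S,f^\flat)$ be the tuple with $u_j$ in the places $j\in S$ and $f^\flat_j$ elsewhere. We have shown that
\begin{equation}\label{expand}
M(f_1,\dots,f_k)-\mc M=\sum_{S\ne\emptyset}\mc E_S+O(\LL^{O(1)}Q^{-c}),\qquad\mc E_S:=M(u_S,f^\flat)-M(v_S,f^\flat).
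\end{equation}
Use \eqref{uv}, applying Lemma \ref{SIEVE} to the first term of $\mc E_S$ and H\"older's inequality with large $r$ to the second. This gives
\begin{equation}\label{trivial}
\mc E_S\ll\LL^{-|S|+\e}.
\end{equation}

\subsection{Independent Sets}
Call $S$ \emph{independent} if the $\dot L_j$, $j\in S$, are linearly independent.

\begin{lem}\label{LINE}
Let $S\ne\emptyset$ be independent. Let $\Psi$ be 1-bounded and supported in $[-2x,2x]^l$. Suppose that for some positive integer $m\le H$, and every $\mbf a\in\Z^l$, the total variation of $\Psi$ on each progression $\n+m\Z\mbf a$ is $O_{\mbf a}(H)$. Then
\[
x^{-l}\sum_{\n}\Psi(\n)\Big(\prod_{j\in S}u_j(L_j(\n))-\prod_{j\in S}v_j(L_j(\n))\Big)\ll H^2\LL^3Q^{-1/2}.
\]
This remains true if each $f_{j,s}$ is restricted to an interval in the definitions of $u_j$ and $v_j$.
\end{lem}

\begin{proof}
Telescope the difference. Each term has $u_j-v_j$ in one place $j$, and $u_i$ or $v_i$ in the others. Choose a bounded $\mbf a$ with $\dot L_j(\mbf a)\ne0$ and $\dot L_i(\mbf a)=0$ for $i\in S\setminus\{j\}$. Split each line $\n+\Z\mbf a$ into $m$ progressions. By partial summation and Lemma \ref{PROJ}, the sum of $\Psi\cdot(u_j-v_j)\circ L_j$ over the line is $O(H^2X\LL^3Q^{-1/2})$. The product of the other factors is constant on the line. By \eqref{uv} and H\"older's inequality, its modulus sums to $O(x^{l-1})$ over the lines meeting $[-2x,2x]^l$.
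\end{proof}

A \emph{$D$-weight} is a function $\Psi=1_\K\,\Theta\prod_jL_j^{it_j}$, where $|t_j|\le D$ and $\Theta$ is 1-bounded of period $m\le D^{2k}$. It satisfies the hypothesis of Lemma \ref{LINE} with $H=D^{2k}\LL$.

Let $S$ be independent. For each $j\notin S$, replace $f_j^\flat$ by the second approximant in \eqref{flat}. By \eqref{sigma}, \eqref{uv} and Lemma \ref{GVN}, this costs $\LL^{O(1)}D^{-c}$. On $\K$, the product of the approximants is a combination of $D$-weights of total mass $(\LL D)^{O(1)}$. Lemma \ref{LINE} gives
\begin{equation}\label{indep}
\mc E_S\ll\LL^{O(1)}\big(D^{-c}+D^{O(1)}Q^{-1/2}\big)\ll\LL^{-g},
\end{equation}
on taking $D$ to be a small power of $Q$, with $B$ large.

Every dependent set has at least $g$ elements. So \eqref{expand}, \eqref{trivial} and \eqref{indep} prove the last assertion of the theorem. For \eqref{main}, it remains to treat the dependent sets of size exactly $g$.

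\subsection{Minimal Dependent Sets}
Assume that $|\K|\asymp x^l$, and fix a dependent $S$ with $|S|=g$. For $j\in S$, split $f_{j,s}$ into pieces $\alpha_j$ supported on $[V_j,2V_j)$, where $V_j\le W$ is a power of $2$. Let $\phi_j$ and $\phi_j'$ be the corresponding pieces of $\LL u_j$ and $\LL v_j$. Let $V_{j_0}$ be the largest $V_j$, and put $V:=3V_{j_0}$ and $Y:=\min\{V,\LL\}$. We shall prove that
\begin{equation}\label{goal}
\Lambda(\phi_S,f^\flat)-\Lambda(\phi'_S,f^\flat)\ll Y^{-c}.
\end{equation}
Each $V$ arises from $O((\log V)^{g-1})$ tuples, and $\log V\ll(\log Y)^{O(1)}$. So summing \eqref{goal} gives $\mc E_S\ll\LL^{-g}$, as required. We write $\lesssim$ for a bound that holds up to a factor $(\log V)^{O(1)}$.

\emph{Step 1: a restriction estimate.} This is a variant of the estimates in \cite{GTr}. We use Ramar\'e's device \cite{Ram} of leaving the small primes unsieved.

Call $\phi$ \emph{sifted} if, for some $3\le z\le x$, it is supported on integers $n\le X$ with no prime factor in $(V,z]$, and $\sum|\phi|^2\ll X\log z$. Both $\phi_j$ and $\phi'_j$ have the form $\alpha_j*H$, where $H$ is supported on integers with no prime factor up to $z$, and
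\begin{equation}\label{H}
\sum_{r\le X/V_j}|H(r)|^2\ll\frac X{V_j}\log z .
\end{equation}
For $\phi_j$ this holds with $z=\sqrt x$. For $\phi'_j$ it holds with $z=w$, by Lemma \ref{MOM}. Hence both functions are sifted. For $V\le y\le W^2$, put $\nu^{(y)}:=\nu_{y,\min\{z,x^{1/\log y}\}}$. At integers with no prime factor in $(V,z]$ we have
\begin{equation}\label{nulow}
\nu^{(y)}\gg\log z/(\log y)^2 .
\end{equation}

Fix a prime $N\asymp x$, with $N/x$ large enough to prevent wraparound below. In the rest of this section, a hat denotes the normalized additive Fourier transform modulo $N$. Let $\phi$ be sifted, and take $J\le\LL^{10}$ distinct frequencies $\xi_1,\dots,\xi_J$. With $y=VJ^C$, \eqref{nuhat} shows that the Gram matrix of the functions $\sqrt{\nu^{(y)}(n)}\,e(n\xi_i/N)$ in normalized $L^2[1,N]$ has norm $O(1)$. By duality and \eqref{nulow},
\[
\sum_{i\le J}|\wh\phi(\xi_i)|^2\ll(\log VJ)^2 .
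\]
For $J>\LL^{10}$, Parseval's identity bounds this sum by $O(\LL)=O(J^{1/10})$. Thus the $J$th largest coefficient is $\lesssim J^{-9/20}$. It follows that
\begin{equation}\label{restr}
\|\wh\phi\|_{\ell^{5/2}}\lesssim1 .
\end{equation}

The $\dot L_j$, $j\in S$, satisfy a unique linear relation up to scaling, and all its coefficients are non-zero. Expanding in Fourier series and applying H\"older's inequality, with $g\ge3$, we find for arbitrary functions modulo $N$ that
\begin{equation}\label{circuit}
\Big|N^{-l}\sum_{\n\ (N)}\Psi(\n)\prod_{j\in S}\psi_j(L_j(\n))\Big|\le\|\wh\Psi\|_{\ell^1}\prod_{j\in S}\|\wh{\psi_j}\|_{\ell^3}.
\end{equation}

\emph{Step 2: a moment bound.} Steps 2 to 4 apply equally to $\phi_j$ and to $\phi_j'$. Write $\phi_j=\nu G_j$, with $\nu:=\nu^{(V)}$. For $a\ge0$, let $\psi_{j,a}:=|\phi_j|1_{2^a\le|G_j|<2^{a+1}}$. This is sifted. By \eqref{nulow}, its Fourier coefficients are at most $2^{-a}N^{-1}\sum\nu|G_j|^2\lesssim2^{-a}$. By \eqref{restr}, $\|\wh{\psi_{j,a}}\|_{\ell^3}\lesssim2^{-a/6}$. The function $\nu1_{[1,X]}$ is sifted too, and
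\[
\nu(1+|G_j|)^{8/7}\ll\nu+\sum_{a\ge0}2^{a/7}\psi_{j,a}.
\]
Therefore \eqref{circuit} gives
\begin{equation}\label{high}
x^{-l}\sum_{\n\in[-2x,2x]^l}\ \prod_{j\in S}\big(1_{[1,X]}\,\nu\,(1+|G_j|)^{8/7}\big)(L_j(\n))\lesssim1 .
\end{equation}
This proves \eqref{goal} when $Y$ is bounded, so we now assume that $Y$ is large.

\emph{Step 3: simplifying the other factors.} Let $3\le D\le Y$. For each $j\notin S$ in turn, replace $f_j^\flat$ by the function $f_{j,D}$ of \eqref{fD}. By \eqref{high}, \eqref{sigma} and H\"older's inequality, Lemma \ref{GVN} applies with $y=V$ and $K\lesssim1$. The cost is $\lesssim D^{-c}$. The product of the $f_{j,D}\circ L_j$ on $\K$ is a combination of $D$-weights of total mass $D^{O(1)}$.

Fix one such weight $\Psi$, with period $m$ as in its definition. For $1/Y\le\eta\le1$, let $\Psi'(\n)$ be the average of $\Psi(\n+m\mbf a)$ over integer vectors $\mbf a\in[1,\eta x/m]^l$. Cauchy--Schwarz and Parseval give
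\[
\|\wh{\Psi'}\|_{\ell^1}\ll(m/\eta)^{l/2}.
\]
Outside an $O(\sqrt\eta\,x)$-neighbourhood of $\partial\K$, we have $\Psi-\Psi'\ll D\sqrt\eta$. By Lemma \ref{SIEVE}, the weight $\prod_{j\in S}\nu\circ L_j$ has mass $O(\sqrt\eta\,x^l)$ on that neighbourhood. By \eqref{high} and H\"older's inequality, replacing $\Psi$ by $\Psi'$ costs $\lesssim D\eta^{1/16}$.

\emph{Step 4: minor arcs.} Write $\phi_{j_0}=\alpha_{j_0}*H$, and apply Cauchy--Schwarz in the variable of $H$, with weight $\nu$. By \eqref{H}, \eqref{nulow} and \eqref{nuhat},
\begin{align*}
\Big|\sum_{n\le X}\phi_{j_0}(n)e(n\theta)\Big|^2&\lesssim\frac XV\sum_{V_{j_0}\le a,a'<2V_{j_0}}\Big|\sum_{r\le X/\max\{a,a'\}}\nu(r)e((a-a')r\theta)\Big|\\
&\ll X^2V^{-c}+X\sum_{1\le d\le V}\min\Big\{\frac XV,\frac1{\|d\theta\|}\Big\}.
\end{align*}
The right side is $O(X^2Y^{-c})$ unless $\|d\theta\|\le YV/X$ for at least $VY^{-1/2}$ values of $d\le V$. In that case Vinogradov's lemma \cite[Lemma 3.2]{GTn} gives $1\le d\le Y^C$ with $\|d\theta\|\le Y^C/X$. Let $\mathfrak M$ be the set of $\xi$ modulo $N$ for which $\theta=\xi/N$ has this last property. Then $|\mathfrak M|\le Y^{O(1)}$, and by \eqref{restr},
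\[
\|\wh{\phi_{j_0}}1_{\mathfrak M^c}\|_{\ell^3}\lesssim Y^{-c}.
\]
By \eqref{circuit}, the frequencies of $\phi_{j_0}$ outside $\mathfrak M$ contribute $\lesssim(m/\eta)^{l/2}Y^{-c}$ to $x^{-l}\sum_{\n}\Psi'(\n)\prod_{j\in S}\phi_j(L_j(\n))$.

\emph{Step 5: major arcs.} A frequency $\xi\in\mathfrak M$ contributes
\[
\wh{\phi_{j_0}}(\xi)\cdot x^{-l}\sum_{\n}\Psi'(\n)\,e\Big(\frac{\xi L_{j_0}(\n)}N\Big)\prod_{j\in S\setminus\{j_0\}}\phi_j(L_j(\n)).
\]
Both factors are $O(\LL^{O(1)})$. Each changes by $O(\LL^{O(1)}Q^{-1/2})$ when the $\phi_j$ are replaced by the $\phi_j'$. For the first factor this follows from Lemma \ref{PROJ} and partial summation. For the second it follows from Lemma \ref{LINE}, with modulus $md$, because $S\setminus\{j_0\}$ is independent.

Altogether, the left side of \eqref{goal} is
\[
\lesssim D^{-c}+D^{O(1)}\big(\eta^{1/16}+\eta^{-l/2}Y^{-c}\big)+\LL^{O(1)}Q^{-1/2}.
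\]
Take $1/\eta$ to be a small power of $Y$, and $D$ a much smaller power. This proves \eqref{goal}, and with it Theorem \ref{MAIN}.\qed

\section{Proofs of Theorems \ref{ONE} and \ref{HAL}}
Apply Lemma \ref{STAR} to each $f_j$. Whatever choices are made, $|\tilde f_j|\le\|\mu_j\|\ll\log\LL$. Write
\[
f_j=\tilde f_j+f_{j,s}*(F_j-F_j^*)+(f_{j,s}*F_j^*-\tilde f_j).
\]
Lemma \ref{GVN} removes the last summands, with error $O(\LL^{-k})$. For the middle summands we use Lemma \ref{STAR} i) and Lemma \ref{SIEVE}. This gives
\begin{equation}\label{tilde}
M(f_1,\dots,f_k)-M(\tilde f_1,\dots,\tilde f_k)\ll\sum_{S\ne\emptyset}\Big(\frac{\log W\log\LL}\LL\Big)^{|S|}\prod_{j\notin S}\|\mu_j\|.
\end{equation}
We shall also use the bound
\begin{equation}\label{dist}
\exp(-\mb D(f,\omega;w,X)^2)\ll\kappa^2\exp(-\mb D(f,\omega;1,X)^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{ONE}]
Make the second choice in Lemma \ref{STAR} for every $\Delta$. Put $\delta_j(\omega):=\min\{1,|t-t_j|\}$ if $\chi=\chi_j$, and $\delta_j(\omega):=1$ otherwise. We claim that for $\omega\in\mc X\setminus\{\omega_j\}$,
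\begin{equation}\label{repel}
\mb D(f_j,\omega;1,X)^2+\mb D(f_j,\omega_j;1,X)^2\ge\tfrac23\log(\delta_j(\omega)\LL^{1-\e})-O(1).
\end{equation}
This is the repulsion of characters used in \cite{BGS}.

Let $d$ be the order of $\chi\bar{\chi_j}$, and put $\theta:=t-t_j$. The left side of \eqref{repel} is at least $\sum_{p\le X}(2-|\omega(p)+\omega_j(p)|)/p$. Keep only the primes $p>\exp(\LL^\e)$. By the Siegel--Walfisz theorem, they contribute
\[
2\int_{\LL^\e}^{\LL}(1-c_d(\theta v))\frac{dv}v+O(1),\qquad c_d(y):=\frac1d\sum_{a=1}^d\Big|\cos\Big(\frac y2+\frac{\pi a}d\Big)\Big|.
\]
At a cost $O(1)$, we may replace $c_d(\theta v)$ by $c_d(0)$ where $|\theta|v\le1$, and by its mean $2/\pi<2/3$ elsewhere. For even $d$ we have $c_d(0)=d^{-1}\cot(\pi/2d)\le2/\pi$. For odd $d\ge3$ we have $c_d(0)=(d\sin(\pi/2d))^{-1}\le2/3$. For $d=1$ we discard the range $|\theta|v\le1$. This proves \eqref{repel}.

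Combine \eqref{repel} with the hypothesis on $\omega_j$. If $\omega_j$ minimizes the distance, then $\exp(-\mb D(f_j,\omega;1,X)^2)\ll\delta_j(\omega)^{-1/3}\LL^{-1/3+\e}$. In the other case the same bound holds with $\delta_j(\omega)^{-2/3}$. By \eqref{dist} and Lemma \ref{STAR} ii), after adjusting $\e$,
\begin{equation}\label{conc}
\int\delta_j(\omega)\,d|\mu_j|(\omega)\ll\LL^{-1/3+\e}.
\end{equation}

Put $\lambda_j:=\int1_{\chi=\chi_j}X^{i(t-t_j)}d\mu_j$, so that $\lambda_j\ll\log\LL$. For typical $n$ we have $\log(X/n_\RR)\le\log W$, and \eqref{conc} gives
\[
\tilde f_j(n)=\lambda_jf_j^{\omega_j}(n)+O(\LL^{-1/3+\e}).
\]
By \eqref{tilde},
\begin{equation}\label{almost}
M(f_1,\dots,f_k)=\lambda_1\cdots\lambda_k\,M(f_1^{\omega_1},\dots,f_k^{\omega_k})+O(\LL^{-1/3+\e}).
\end{equation}

Suppose that some $|t_j|>Q/2$. Then the average on the right is $O(1/\LL)$, by Lemma \ref{GVN} and Lemma \ref{MODEL} i). The same argument for the functions $n^{it_j}$, with Lemma \ref{LOCAL}, gives $M_\infty(\mbf\omega)\ll1/\LL$. The theorem follows in this case, so assume that all $|t_j|\le Q/2$.

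By Lemma \ref{LOCAL} and \eqref{Mp},
\[
M(f_1^{\omega_1},\dots,f_k^{\omega_k})=M_\infty(\mbf\omega)\prod_{p\le Q}M_p(\mbf\omega)\prod_j\rho_j+O(1/Q),\qquad\rho_j:=\frac1\kappa\sum_{m\ w\text{-smooth}}\frac{h_j(m)}m .
\]
It remains to identify $\lambda_j\rho_j$. Let $x/\sqrt W\le Y\le x$. The estimate in the proof of Lemma \ref{PROJ}, partial summation and \eqref{orth} give
\[
\sum_{r\le Y}F_j^*(r)\bar{\omega_j}(r)=\frac Y\kappa\int\wh{F_j^*}(\omega)1_{\chi=\chi_j}\frac{Y^{i(t-t_j)}}{1+i(t-t_j)}\,d_R\omega+O(YR^{-1/3}).
\]
The range $|t|>Q$ contributes $O(\log\LL/Q)$ to the integral. By \eqref{conc}, the rest is $\lambda_j+O(\LL^{-1/3+\e})$. Take $Y=x/m$, multiply by $h_j(m)$, and sum over $w$-smooth $m\le\sqrt W$. By Lemma \ref{STAR} i), replacing $F^*_j$ by $F_j$ costs $O(x\LL^{-1+\e})$, and larger $m$ are negligible. Hence
\[
\frac1x\sum_{n\le x}h_j(n)=\lambda_j\rho_j+O(\LL^{-1/3+\e}).
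\]
Inserting this in \eqref{almost} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HAL}]
Write $\mc D_j:=\mc D(f_j)$. In Lemma \ref{STAR}, make the first choice when $\Delta/\LL\le e^{-\mc D_j}$, and the second for the remaining $O(1+\mc D_j)$ values of $\Delta$. By ii) of that lemma and \eqref{dist},
\[
\int e^{-\mb D(f_j,\omega;1,w)^2}d|\mu_j|(\omega)\ll(1+\mc D_j)e^{-\mc D_j},\qquad\|\mu_j\|\ll\kappa^2(1+\mc D_j)e^{-\mc D_j}.
\]
The second bound shows that the right side of \eqref{tilde} is acceptable.

If a large prime $p$ divides $q_j$, then the generalized von Neumann inequality on $\Z_p$ and Lemma \ref{MODEL} i) give $|M_p(\mbf\omega)|\le\|f_{j,p}^{\omega_j}\|_{U^k(\Z_p)}\le e^{-2k/p}$. Using \eqref{Mp} for the other primes, we get
\[
\prod_{p\le w}|M_p(\mbf\omega)|\ll\prod_je^{-\mb D(f_j,\omega_j;1,w)^2}.
\]
Integrate this against $|\mu_1|\times\dots\times|\mu_k|$ and apply Lemma \ref{LOCAL}. Up to a negligible error, $M(\tilde f_1,\dots,\tilde f_k)\ll\prod_j(1+\mc D_j)e^{-\mc D_j}$.
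\end{proof}

\section{Proof of Proposition \ref{SHARP}}
i) Let $S$ be dependent, with $|S|=g$. There are non-zero integers $a_j$, $j\in S$, such that $\sum_{j\in S}a_jL_j$ is a constant $a_0$. Take a large constant $p_0$, and let $m_j$ be the $p_0$-smooth part of $L_j(\mbf1)$, where $\mbf1=(1,\dots,1)$. If $D$ is a high power of $\prod_{p\le p_0}p$, then the forms $L_j(\mbf1+D\n)/m_j$, $j\in S$, have integer coefficients, and their product has no fixed prime divisor. They form a system of complexity one. By \cite{GT}, there are $\gg x^l\LL^{-g}$ points $\n\in[x/2,x]^l$ for which
\[
L_j(\n)=m_jp_j,\quad p_j\text{ prime}\qquad(j\in S).
\]
These primes exceed $X/C$ for a constant $C$.

Put $f_j=1$ for $j\notin S$. For $j\in S$, take $f_j(p)=1$ for $p\le C$, and any given values of modulus $1$ for $C<p\le X/C$. For $X/C<p\le X$, set
\[
f_j(p):=z_j\,e(\theta a_jm_jp),\qquad|z_j|=1,\quad\theta\in[0,1].
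\]
Average $M(f_1,\dots,f_k)-\mc M$ against $e(-a_0\theta)\prod_{j\in S}\bar{z_j}$, over $\theta$ and the $z_j$.

From $M$ we obtain $x^{-l}$ times the number of $\n$ for which each $L_j(\n)$, $j\in S$, has a prime factor $p_j>X/C$, and $\sum_{j\in S}a_jm_jp_j=a_0$. This is $\gg\LL^{-g}$.

By \eqref{Mp}, $\mc M$ depends on $\theta$ and the $z_j$ only through the factor
\[
\exp\Big(\sum_{j\in S}\ \sum_{X/C<p\le X}\frac{f_j(p)\bar{\omega_j}(p)}p+O\Big(\frac1x\Big)\Big)
\]
of its integrand. The exponent is bounded, and has mean square $O(1/x)$ in $\theta$. So $\mc M$ contributes $O(Q^{O(1)}x^{-1/2})$ to the average.

Hence some choice of $\theta$ and the $z_j$ gives $|M-\mc M|\gg\LL^{-g}$. Both quantities involve only primes up to $X$. We can therefore make these choices successively along a rapidly increasing sequence of $x$, and this proves i).

\medskip
ii) The exponent $1/3$ occurs for arithmetic progressions in \cite{BGS}, and we use the familiar example built from a cubic character. Let $\psi$ be a cubic character modulo $7$. Let $f_1$ be completely multiplicative, with $f_1(7)=0$ and
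\[
f_1(p)=\tfrac23+\tfrac23\psi(p)-\tfrac13\bar\psi(p)\in\{1,e(1/6),e(-1/6)\}\qquad(p\ne7).
\]
Then $f_1\bar\psi=\bar{f_1}$. Take $f_2=1$, $\mbf L=(7n_1+a,n_2)$ with $1\le a\le6$, and $\K=(0,x]^2$. Expanding in characters modulo $7$ and applying the Selberg--Delange method gives
\[
M(f_1,f_2)=(b+\bar b\,\psi(a)+o(1))\,\LL^{-1/3}
\]
for a constant $b\ne0$.

Choose $\omega_1,\omega_2$ as in Theorem \ref{ONE}, independently of $a$. Up to a negligible error, the main term there depends on $a$ only through $M_7$. As a function of $a$, this factor is a multiple, possibly zero, of a single character modulo $7$. By orthogonality, the error is $\gg\LL^{-1/3}$ for at least one $a$.\qed

\end{document}
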